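\documentclass[11pt]{amsart}
\calclayout
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\LL{\mathcal L}
\def\SL{\mathcal S_\Lambda}
\def\Sg{\mathfrak S}
\def\ii{\mathrm i}
\def\ve{\varepsilon}
\def\vv{\operatorname{v}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title{On quadratic Waring's problem for almost all forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11E12, 11E25, 11D85, 11H06, 11P55}

\begin{abstract}
We determine asymptotically how many squares of integral linear forms are needed to represent almost every positive definite integral quadratic form of large rank $n$ and determinant about $D^n$. There is a transition at $D\asymp n\log n$: below it almost no form is a sum of squares, and above it almost every form is. If $D/(n\log n)\to\infty$, the least number of squares is almost always
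\[
n+(1+o(1))\frac{n\log n}{2\log(D/(n\log n))}+O(1).
\]
For $D=n^a$ this is asymptotic to $\frac{2a-1}{2a-2}n$, and for suitable larger $D$ we obtain the exact value. These results follow from a local-global principle for almost all forms, which is uniform in the rank and holds at the optimal determinant in all codimensions down to three.
\end{abstract}

\maketitle

\section{Introduction}

In 1930 Mordell \cite{Mo30} proposed to extend Lagrange's four-square theorem from integers to quadratic forms. Two questions arise: which positive definite integral forms are sums of squares of integral linear forms, and how many squares does such a form need? Both concern the \emph{length} $\ell(L)$ of a positive definite integral lattice $L$. This is the least $m$ for which $L$ is represented by the standard lattice $I_m$, or $\infty$ if there is no such $m$. In rank $n\le5$ one always has $\ell(L)\le n+3$ \cite{Ko,Mo30}, whereas $\ell(E_6)=\infty$ \cite{Mo37}.

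Most later work deals with $g_\Z(n)$, the largest finite length in rank $n$. Kim and Oh \cite{KO} found $g_\Z(6)=10$. Beli, Chan, Icaza and Liu \cite{BCIL} proved $g_\Z(n)\le e^{O(\sqrt n)}$, and showed along the way that a lattice whose minimum exceeds $e^{C\sqrt n}$ has length $O(n^2)$. Kr\'asensk\'y and Yatsyna \cite{KY} proved $g_{\mathcal O}(r)\le g_\Z(rd)$ for every order $\mathcal O$ of degree $d$, so the problem over number fields also leads to $\Z$-lattices of large rank.

Every lattice of rank $n$ is locally represented by $I_{n+3}$, so a larger length is a failure of the local-global principle. For \emph{fixed} rank this principle is known for lattices of sufficiently large minimum. It is due to Hsia, Kitaoka and Kneser \cite{HKK} when $m\ge2n+3$. Under additional local hypotheses it was extended to bounded codimension by Ellenberg and Venkatesh \cite{EV}, and it was made effective in codimension at least three by Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}. These theorems do not identify the size at which the principle begins to hold as the rank grows.

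We find this size, and so answer both questions, for almost all lattices. For $D\ge1$ let $\LL_n(D)$ be the set of isometry classes of positive definite integral lattices of rank $n$ with $D^n\le\det L\le2D^n$. As usual, a class has mass $1/|O(L)|$, and $\PP$ is the probability on $\LL_n(D)$ proportional to the mass. A property holds for \emph{almost all} $L\in\LL_n(D)$ if its probability tends to $1$ as $n\to\infty$. The parameters $D$ and $m$ may depend on $n$ in any way.

\begin{theorem}\label{th:length}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item If $D\le C^{-1}n\log n$, then almost no $L\in\LL_n(D)$ is a sum of squares.
\item If $D\ge Cn\log n$, then almost every $L\in\LL_n(D)$ is a sum of squares.
\item Suppose that $D/(n\log n)\to\infty$, and put
\[
\lambda=\frac{n\log n}{2\log\bigl(D/(n\log n)\bigr)}.
\]
For each fixed $\ve\in(0,1)$, almost every $L\in\LL_n(D)$ satisfies
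\[
(1-\ve)\lambda<\ell(L)-n-1\le\max\bigl(2,\lceil(1+\ve)\lambda\rceil\bigr).
\]
\end{enumerate}
\end{theorem}

For example, almost all lattices in $\LL_n(D)$ have
\[
\ell(L)=\begin{cases}
\bigl(\frac{2a-1}{2a-2}+o(1)\bigr)n&\text{if $D=n^a$ with $a>1$ fixed},\\[2pt]
n+\bigl(\frac12+o(1)\bigr)\log n&\text{if }D=e^n,\\[2pt]
n+4&\text{if }D=n^{n/5},\\[2pt]
n+3&\text{if }D=n^{n/3}.
\end{cases}
\]
Parts (2) and (3) come from the following more precise statement, where $r_m(L)$ is the number of representations of $L$ by $I_m$.

\begin{theorem}\label{th:main}
There is an absolute constant $C_0$ with the following properties.
\begin{enumerate}
\item If $n+3\le m\le n^2$ and $(D/m)^{m-n-1}\ge C_0^m\,n^{n/2}$, then $I_m$ represents almost every $L\in\LL_n(D)$. If moreover $m-n\to\infty$, then for almost every $L$
\[
r_m(L)=(1+o(1))\,\beta\,(\det L)^{(m-n-1)/2},\qquad \beta=\prod_{\nu=m-n+1}^m\frac{\pi^{\nu/2}}{\Gamma(\nu/2)}.
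\]
\item If $n+1\le m\le D$ and $(D/m)^{m-n-1}\le C_0^{-m}n^{n/2}$, then $I_m$ represents almost no $L\in\LL_n(D)$.
\end{enumerate}
\end{theorem}

The main term in (1) is the archimedean factor in Siegel's formula. Thus $I_m$ represents almost every lattice essentially as soon as that formula predicts one representation. Since almost all members of $\LL_n(D)$ have minimum $\gg nD$ (Lemma \ref{le:typical}), part (2) also limits the theorems quoted above. For instance, the bound on the minimum in \cite{HKK} must be $\gg n^{5/2}$ for $I_{2n+3}$.

Let us compare this with earlier analytic work. Dietmann and Harvey \cite{DH} used the circle method to count representations of individual forms of fixed rank, with $m$ large in terms of $n$. Schulze-Pillot \cite{SP} averaged over binary forms represented by a quaternary form. Sardari \cite{Sa} studied the variance when the \emph{representing} lattice runs through its genus. In our setting the representing lattice is the single class $I_m$, the codimension may be as small as three, and the dependence on the rank is the main issue.

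Part (2) is a counting argument, given in Section \ref{se:obs}. Part (1) rests on a mean square estimate, Theorem \ref{th:variance}, which we prove by the circle method on the space of symmetric matrices. As in the work of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, Weyl differencing bounds a theta series by the Gaussian mass of a symplectic lattice of rank $2n$. The usual estimates for this mass lose a factor at least exponential in $n$, and we cannot afford the $m$-th power of such a factor. We use instead a reverse Minkowski inequality that does not involve the rank (Lemma \ref{le:RM}). It is deduced from theorems of Regev and Stephens-Davidowitz \cite{RS}, Klartag and Lehec \cite{KL}, and Gowers, Green, Manners and Tao \cite{GGMT}. Section \ref{se:end} treats the singular series and completes the proofs.

We do not determine the order of growth of $g_\Z(n)$, since a maximum may be attained on exceptional lattices. We also leave open the constant in the transition at $D\asymp n\log n$, and the corresponding statements over other totally real fields.

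\section{Preliminaries}\label{se:prelim}

Throughout, $n$ is sufficiently large. The letter $C$ denotes positive absolute constants, which may change from line to line, and implied constants are absolute. We write $\|G\|$ for the operator norm of a matrix and $G[x]=x^{\mathrm T}Gx$. Symmetric matrices carry the measure $dG=\prod_{\alpha\le\alpha'}dG_{\alpha\alpha'}$.

\subsection{Euclidean lattices, Gaussian mass}
The covolume of a Euclidean lattice $A$ in its span is $\vv(A)$, with $\vv(0)=1$. If $A'\subset A$ is primitive, then $A/A'$ is the projection of $A$ orthogonally to $A'$. If also $\vv(A)=1$, then the annihilator of $A'$ in the dual lattice $A^*$ has covolume $\vv(A')$. Any two sublattices satisfy
\begin{equation}\label{eq:submod}
\vv(A'\cap A'')\vv(A'+A'')\le\vv(A')\vv(A''),
\end{equation}
see \cite{Gr}. For a discrete set $S$ put $\rho(S)=\sum_{x\in S}e^{-\pi|x|^2}$. Poisson summation gives
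\begin{equation}\label{eq:poisson}
\rho(A/s)=\frac{s^{\rk A}}{\vv(A)}\rho(sA^*),\qquad \rho(A+y)\le\rho(A),\qquad\rho(A)\le\rho(A')\rho(A/A').
\end{equation}

\begin{definition}
A lattice $A\subset\R^n$ of rank $n$ and covolume one is \emph{$K$-sparse} if $\rho(KA\setminus0)\le2^{-n}$. A lattice $\Lambda\subset\R^n$ is \emph{good} if $\Lambda^*$ is $48$-sparse. An integral lattice $L$ is \emph{typical} if $L$ and $L^*$, rescaled to covolume one, are both $4$-sparse.
\end{definition}

Nonzero vectors of a $K$-sparse lattice have length at least $\sqrt n/(3K)$. By Minkowski's theorem and the inequality $\rho(sS)\le\rho(S)^{s^2}$ for $s\ge1$, a good $\Lambda$ therefore satisfies
\begin{equation}\label{eq:good}
\vv(N)\ge C^{-\rk N}\ \text{ for all }N\subset\Lambda^*,\qquad\rho(s\Lambda^*\setminus0)\le2^{-n(s/48)^2}\ \text{ for }s\ge48.
\end{equation}

\subsection{A reverse Minkowski inequality}
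A lattice is \emph{stable} if it has covolume one and all its sublattices have covolume at least one. We use two known results.

\begin{enumerate}
\item[(a)] \emph{A stable lattice of rank $k$ has covering radius at most $C\sqrt k$.} This is proved in \cite[Sec.~6]{RS} with $C$ a multiple of the slicing constant in dimension $k$, and that constant is bounded by \cite{KL}.
\item[(b)] \emph{If $S$ is a finite subset of a lattice and $|S+S|\le E|S|$, then at least $E^{-C}|S|$ of its elements lie in one coset of a sublattice of rank at most $C\log E$} \cite[Thm.~1.3]{GGMT}.
\end{enumerate}

\begin{lemma}\label{le:RM}
If all sublattices of $A$ have covolume at least one, then for $\tau\ge4$
\[
\rho(A/\sqrt2)\le C\rho(A/\tau)^{C/\log\tau}.
\]
\end{lemma}
\begin{proof}
We first show that $\rho(A/\sqrt2)\le C^{\rk A}$. The successive quotients in the canonical filtration of $A$ \cite{Gr} are stable lattices dilated by factors at least one. By \eqref{eq:poisson} we may thus assume that $A$ is stable, of rank $k$. Its Voronoi cell has volume one, and (a) gives $|x+y|^2\le2|x|^2+Ck$ for $x\in A$ and $y$ in this cell. Hence $\rho(A/\sqrt2)\le C^k\int_{\R^k}e^{-\pi|z|^2/4}dz\le C^k$.

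Now put $h=\log\rho(A/\tau)+\log\tau$ and $x_0=2\sqrt h$, and let $A_x$ be the set of vectors of $A$ of length at most $x$. Then $|A_{\tau x_0}|\le e^{h+\pi x_0^2}\le e^{14h}$. Among the radii $x_0,2x_0,4x_0,\dots$ there is therefore one, say $x$, with $|A_{2x}|\le E|A_x|$, where $\log E=14h/\lfloor\log_2\tau\rfloor$. By (b), a set $S'\subset A_x$ of size at least $E^{-C}|A_x|$ lies in a coset of a sublattice $A'$ of rank at most $C\log E$. The number of cosets of $A'$ that meet $A_x$ is at most $|A_x+S'|/|S'|\le E^C$. Using \eqref{eq:poisson} and the first paragraph for $A'$, we get $\rho(A_x/\sqrt2)\le E^C$. The vectors outside $A_x$ contribute at most $e^{-\pi x_0^2/4}\rho(A/2)\le1$.
\end{proof}

\subsection{Averages over lattices}
Let $\mu$ be the invariant probability measure on lattices $\Lambda\subset\R^n$ of covolume one. For $0<j<n$, the average number of primitive sublattices of rank $j$ and covolume at most $x$ is $c_{n,j}x^n$, where
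\[
c_{n,j}=c_{n,n-j}=\frac1n\binom nj\frac{V_{n-j+1}\cdots V_n}{V_1\cdots V_j}\cdot\frac{\zeta(2)\cdots\zeta(j)}{\zeta(n-j+1)\cdots\zeta(n)}\le C^n
\]
and $V_\nu$ is the volume of the unit ball in $\R^\nu$ \cite{Th}. The upper bound $C^nx^n$ trivially holds for $j=0$ and $j=n$ too.

\begin{lemma}\label{le:flags}
The average number of pairs of mutually orthogonal primitive sublattices $M\subset\Lambda$, $N\subset\Lambda^*$ of ranks $l$, $j$ with $\vv(M)\le x$, $\vv(N)\le y$ is at most $C^nx^{n-j}y^{n-l}$.
\end{lemma}
\begin{proof}
The cases $j=0$ and $j=n$ are immediate. Otherwise, $b=\vv(N)$ has intensity $nc_{n,j}b^{n-1}db$. Given $b$, the lattice $\Lambda\cap N^\perp$ has covolume $b$, and its shape is invariantly distributed, by invariance under the stabiliser of its span. It thus contains on average at most $C^n(xb^{-l/(n-j)})^{n-j}=C^nx^{n-j}b^{-l}$ admissible $M$. Integrate over $b\le y$.
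\end{proof}

Let $\SL$ be the $\Z$-span of the matrices $ww^{\mathrm T}$ with $w\in\Lambda$. It consists of the symmetric matrices $G$ that are integral as bilinear forms on $\Lambda^*$. For positive definite $G\in\SL$ we get an integral lattice $L_G=(\Lambda^*,G)$ of determinant $\det G$, and its representations by $I_m$ are the solutions of
\begin{equation}\label{eq:rep}
w_1w_1^{\mathrm T}+\dots+w_mw_m^{\mathrm T}=G,\qquad w_1,\dots,w_m\in\Lambda.
\end{equation}

Write a positive definite matrix as $G=t^{1/n}G_1$ with $\det G_1=1$, so that $dG=t^{(n-1)/2}dt\,dG_1$ for an invariant measure $dG_1$. By Minkowski's volume formula \cite{Si2}, a fundamental domain for $\mathrm{GL}_n(\Z)$ has $dG_1$-measure
$u_n=\prod_{\nu=2}^n\pi^{-\nu/2}\Gamma(\nu/2)\zeta(\nu)$.
Unfolding the sum over the Gram matrices of a class $L$ of determinant $d$ gives, for $\kappa\ge0$,
\begin{equation}\label{eq:unfold}
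\int\sum_{G\in\SL,\ L_G\simeq L}\kappa(G)\,d\mu(\Lambda)=\frac2{u_n|O(L)|}\int\kappa(d^{1/n}G_1)\,dG_1.
\end{equation}

\section{Observations about \texorpdfstring{$\LL_n(D)$}{Ln(D)}}\label{se:obs}

We first record two consequences of Siegel's theory. They allow us to pass from the lattices $\SL$ to the probability $\PP$.

\begin{lemma}\label{le:mass}
For $D\ge2$, the total mass of $\LL_n(D)$ is $\gg n^{-1}u_n(2D^n)^{(n+1)/2}$.
\end{lemma}
\begin{proof}
Let $d$ be odd and square-free, with $\omega$ prime factors. There are at least $2^\omega$ genera of odd positive definite lattices of rank $n$ and determinant $d$. Indeed, there are two possible symbols at each $p\mid d$, and the oddity formula can always be met by the choice of the $2$-adic symbol \cite[Ch.~15, Thm.~11]{CS}.

By the mass formula \cite{CS4}, each of these genera has mass $\gg u_n\prod_p2m_p$. Here $2m_2\gg1$, since the $2$-adic lattice is odd unimodular. For odd $p$ one has $2m_p\ge(1+p^{-2})^{-1}$ if $p\nmid d$, and $2m_p\ge\frac12p^{(n-1)/2}(1+p^{-2})^{-1}$ if $p\mid d$. So the classes of determinant $d$ have total mass $\gg u_nd^{(n-1)/2}$. Finally, there are $\gg D^n/n$ such $d$ between $(1-1/n)2D^n$ and $2D^n$.
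\end{proof}

\begin{lemma}\label{le:typical}
A lattice in $\LL_n(D)$ is typical with probability $1-O(2^{-n})$.
\end{lemma}
\begin{proof}
Fix a genus with quadratic form $Q$, elementary divisors $d_1,\dots,d_n$ and determinant $\delta^n$. By Siegel's theorem \cite{Si}, the average of $\sum_{x\in L}e^{-\pi yQ(x)}$ over the genus is
\[
1+\delta^{-n/2}\sum_{a/q\in\Q}H(a/q)\,(y+\ii a/q)^{-n/2},
\]
where $H(a/q)$ is the mean value of $e^{\pi\ii aQ(x)/q}$ on $L$. For $a/q$ in lowest terms, squaring this mean gives $|H(a/q)|^2\le\prod_\nu\gcd(q,d_\nu)/q$. Put $\eta_q=\prod_\nu(\gcd(q,d_\nu)/d_\nu)^{1/n}$. The term of $a/q$ is then at most $\eta_q^{n/2}|qy+\ii a|^{-n/2}$ in absolute value.

Take $y=16/\delta$, so that $\eta_q\le qy/16$. The term $a=0$ equals $4^{-n}$. For a given $q$, the terms with $a\ne0$ contribute
\[
\ll\eta_q^{n/2}\max(1,qy)^{1-n/2}\ll4^{-n}\eta_q^3\max(1,qy)^{-2}.
\]
For every $d$ and $T>0$ we have $\sum_{q\le T}\gcd(q,d)^3\le T\sum_{e\mid d}e^2\le2Td^2$. H\"older's inequality now gives $\sum_{q\le T}\eta_q^3\le2T/\delta$, so the sum over $q$ is $O(4^{-n})$ by partial summation.

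By Markov's inequality, the rescaled $L$ is $4$-sparse outside a proportion $O(2^{-n})$ of the mass of the genus. The same argument applies to the genus of the duals, scaled to be integral.
\end{proof}

\begin{lemma}\label{le:transfer}
Let $D\ge2$ and $w>0$. Let $\kappa\ge0$ satisfy $\int\kappa\,dG\ge1/2$ and be supported on positive definite $G$ with
\begin{equation}\label{eq:support}
\|G\|\le144(\det G)^{1/n},\qquad|\log(\det G/D^n)|\le w.
\end{equation}
Put $\kappa_s(G)=e^{-s(n+1)/2}\kappa(e^{-s/n}G)$. If $\mathcal B\subset\LL_n(D)$ satisfies
\[
\int_{\Lambda\ \mathrm{good}}\ \sum_{G\in\SL,\ L_G\in\mathcal B}\kappa_s(G)\,d\mu(\Lambda)\le\ve\qquad\text{for }-w\le s\le w+\log2,
\]
then $\PP(\mathcal B)\ll(1+nw)\ve+2^{-n}$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:typical} we may assume that all $L\in\mathcal B$ are typical. If $L_G$ is typical and $\|G\|\le144(\det G)^{1/n}$, then $\Lambda$ is good. Hence the restriction to good $\Lambda$ can be dropped.

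Let $L$ have determinant $d=e^xD^n$. Apply \eqref{eq:unfold} to $\kappa_s$ and integrate over $s\in\R$. The result is $2d^{-(n+1)/2}(u_n|O(L)|)^{-1}\int\kappa\,dG$, and only the range $|s-x|\le w$ contributes. Consequently, the classes in $\mathcal B$ for which $x$ lies in a given interval of length $1/n$ satisfy
\[
\sum_L\frac{(\det L)^{-(n+1)/2}}{|O(L)|}\le u_n(2w+1/n)\ve.
\]
Summing a geometric series over such intervals, we find that $\mathcal B$ has mass $\ll u_n(w+1/n)\ve(2D^n)^{(n+1)/2}$. Now use Lemma \ref{le:mass}.
\end{proof}

This already yields the negative halves of our theorems. The bound on the number of squares by the dual minimum, used at the end of the next proof, goes back to Conway and Sloane \cite{CS5}.

\begin{proof}[Proof of Theorem \ref{th:main} (2) and Theorem \ref{th:length} (1)]
Let $m\ge n$ and $D\ge2$. Let $\kappa$ be the uniform probability density on the ball $\|G-D\cdot1\|\le D/2$, and take $w=n$. A symmetric matrix with independent entries uniform in $[-1,1]$ has norm at most $C\sqrt n$ with probability at least $1/2$. In the relevant range of $s$ we thus have $\kappa_s\le C^{n^2}n^{n^2/4}D^{-n(n+1)/2}$, and $\tr G\le CnD$ on the support of $\kappa_s$.

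Put $\sigma=48\max(1,D/m)^{1/2}$. For good $\Lambda$, the number of $m$-tuples in $\Lambda$ with $\sum|w_\nu|^2\le CnD$ is at most $e^{CnD/\sigma^2}\rho(\Lambda/\sigma)^m\le(C\sigma)^{nm}$, by \eqref{eq:poisson} and \eqref{eq:good}. So \eqref{eq:rep} and Lemma \ref{le:transfer} give
\begin{equation}\label{eq:count}
\PP\bigl(\ell(L)\le m\bigr)\ll C^{nm}\max(1,D/m)^{nm/2}\,n^{n^2/4}D^{-n(n+1)/2}+2^{-n}.
\end{equation}
If $m\le D$, the first term is at most $\bigl(C^m(D/m)^{m-n-1}n^{-n/2}\bigr)^{n/2}$. This proves Theorem \ref{th:main} (2).

The coordinate functions of a representation of $L$ by $I_m$ are vectors of $L^*$ whose squared lengths add up to $n$. If $L$ is typical, each nonzero one has squared length $\gg n/D$. Thus a typical sum of squares has $n\le\ell(L)\le C_1D$, with $C_1\ge1$ absolute. If $D<n/C_1$ there is no such lattice. Otherwise take $m=\lceil C_1D\rceil$ in \eqref{eq:count}. The first term is then at most $C^{nD}n^{-n^2/4}$, which tends to zero if $D/(n\log n)$ is below a small absolute constant.
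\end{proof}

\section{The main proof}\label{se:proof}

In this section $m=n+1+c\le n^2$ with $c\ge2$, and $\sigma$, $\tau$ are real numbers with
\begin{equation}\label{eq:hyp}
\sigma^c\ge A_0^m\,n^{n/4},\qquad\sigma^{1/20}\le\tau\le\sigma^{1/10}.
\end{equation}
Here $A_0$ is a sufficiently large absolute constant, on which the constants $C$ do not depend. Note that $\sigma\ge A_0$ and $\tau^c\ge A_0^{m/20}$.

For a real symmetric matrix $\Theta$ put
\[
\vartheta(\Theta)=\sigma^{-n}\sum_{w\in\Lambda}e^{-\pi|w|^2/\sigma^2+\pi\ii\Theta[w]},\qquad\vartheta(\Theta)^m=\sum_{G\in\SL}f(G)e^{\pi\ii\tr\Theta G}.
\]
Thus $f(G)$ is $\sigma^{-nm}e^{-\pi\tr G/\sigma^2}$ times the number of solutions of \eqref{eq:rep}. Its continuous analogue is the Wishart density \cite[Sec.~3.2]{Mu}
\[
\phi(G)=\sigma^{-nm}e^{-\pi\tr G/\sigma^2}\beta\,(\det G)^{c/2},
\]
supported on positive definite $G$, with Fourier transform
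$\hat\phi(\Theta)=\int\phi(G)e^{\pi\ii\tr\Theta G}dG=\det(1-\ii\sigma^2\Theta)^{-m/2}$.
By Plancherel's theorem,
\[
\|\phi\|_2^2=2^{-n}J,\qquad\text{where}\quad J=\sigma^{-n(n+1)}I,\quad I=\int_{\Sym_n(\R)}\det(1+B^2)^{-m/2}dB.
\]
We also need the truncation
\[
\phi_0(G)=2^{-n}\int_{\|\sigma^2\Theta\|\le\tau}\hat\phi(\Theta)e^{-\pi\ii\tr\Theta G}d\Theta.
\]

Call $\Theta$ rational, integral or even if it is so as a bilinear form on $\Lambda$. The integral forms make up a lattice of covolume $1$. The even ones make up a lattice of covolume $2^n$, modulo which $\vartheta$ is periodic. For rational $R$, let $q(R)$ be the index in $\Lambda$ of $\{h\in\Lambda:Rh\in\Lambda^*\}$, and let $\gamma(R)$ be the mean value of $e^{\pi\ii R[w]}$ on $\Lambda$. The truncated singular series is
\[
\Sg_\tau(G)=\sum_{q(R)\le\tau}\gamma(R)^me^{-\pi\ii\tr RG},
\]
where $R$ runs modulo even forms. It depends only on the isometry class of $(\Lambda^*,G)$.

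\begin{theorem}\label{th:variance}
Under \eqref{eq:hyp} we have $\|\phi-\phi_0\|_2^2\le e^{-n}\|\phi\|_2^2$ and
\[
\int_{\Lambda\ \mathrm{good}}\ \sum_{G\in\SL}|f(G)-\Sg_\tau(G)\phi_0(G)|^2\,d\mu(\Lambda)\le e^{-n}\|\phi\|_2^2.
\]
\end{theorem}

\subsection{A pointwise bound for the theta series}
The size of $\vartheta(\Theta)$ is governed by rational approximations to a block of $\Theta$. Such an approximation is a triple $(M,N,R)$ of the following kind. The lattices $M\subset\Lambda$ and $N\subset\Lambda^*$ are primitive and mutually orthogonal. With $N^0=\Lambda\cap N^\perp$, the map $R\colon M\times N^0\to\Q$ is bilinear, and symmetric on $M\times M$. We write
\[
l=\rk M,\quad j=\rk N,\quad k=n-l-j,\quad a=\vv(M),\quad b=\vv(N)=\vv(N^0),
\]
and let $q$ be the index in $M$ of $\{h\in M:R(h,N^0)\subset\Z\}$. Define a linear map $B\colon\R M\to\R N^0$ by
$x\cdot Bh=\sigma^2(x\cdot\Theta h-R(h,x))$.
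In suitable orthonormal bases, $B$ consists of a symmetric $l\times l$ block $B_1$ above a $k\times l$ block $B_2$. If $1+B^{\mathrm T}B$ has eigenvalues $\xi_1^2,\dots,\xi_l^2$ with $\xi_\nu\ge1$, put
\[
\Delta(B)=\prod_\nu\xi_\nu,\qquad\Xi(B)=\prod_\nu\max(1,\xi_\nu/\tau).
\]
When $j=k=0$, the triple is just a rational form $R$ on $\Lambda$, with $q=q(R)$ and $B=\sigma^2(\Theta-R)$.

\begin{lemma}\label{le:pointwise}
There is $t\in[0,c/8]$, depending only on $m$ and $\tau$, with the following property. For every good $\Lambda$ and every $\Theta$, some triple satisfies $a\le C^j\sigma^l$ and
\[
|\vartheta(\Theta)|^{2m}\le C^{(1+j+k)m}\sigma^{-(2j+k)m}(abq)^{t-m}\Delta(B)^{-m}\,\Xi(B)^t.
\]
\end{lemma}
\begin{proof}
Consider the lattice
\[
\Gamma=\bigl\{(h/\sigma,\ \sigma(\Theta h-u)):h\in\Lambda,\ u\in\Lambda^*\bigr\}\subset\R^{2n},
\]
whose elements we label by $(h,u)$. The standard symplectic form restricts to the unimodular form $h'\cdot u-h\cdot u'$ on $\Gamma$. In particular $\vv(\Gamma)=1$, and $\Gamma^*$ is isometric to $\Gamma$. In the double sum for $|\vartheta|^2$, write the two variables as $x\pm h/2$ and apply Poisson summation in $x\in\Lambda+h/2$. This gives
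\begin{equation}\label{eq:weyl}
|\vartheta(\Theta)|^2\le\sigma^{-n}2^{-n/2}\rho(\Gamma/\sqrt2)=\sigma^{-n}2^{n/2}\rho(\sqrt2\,\Gamma).
\end{equation}

Among the sublattices of $\Gamma$ of least covolume, the zero lattice being allowed, let $\Pi$ have the least rank. It is primitive, and its symplectic complement $\Pi'\subset\Gamma$ has the same covolume. By \eqref{eq:submod}, so does $\Pi\cap\Pi'$. Hence $\Pi\subset\Pi'$, that is, $\Pi$ is isotropic.

Let $N=\{u:(0,u)\in\Pi\}$, and let $M$ be the saturation of the projection of $\Pi$ to $\Lambda$. Define $R$ by $R(h,x)=u\cdot x$ for $(h,u)\in\Q\Pi$ and $x\in N^0$. Isotropy shows that $(M,N,R)$ is a triple, and primitivity shows that the projection of $\Pi$ has index $q$ in $M$. The quotient of $\Pi$ by its sublattice $\sigma N$ consists of the vectors $(h,Bh)/\sigma$ with $h$ in this projection. Therefore
\begin{equation}\label{eq:covol}
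\vv(\Pi)=\sigma^{j-l}abq\,\Delta(B).
\end{equation}
Since $\vv(\Pi)\le1$ and $b\ge C^{-j}$, we obtain $a\le C^j\sigma^l$.

Put $A_1=\Gamma/\Pi$ and $A_2=\Gamma/\Pi'$. Their ranks are $n+k$ and $n-k$, and their duals are isometric to $\Pi'$ and $\Pi$. By the minimality of $\vv(\Pi)=\vv(\Pi')$, all their sublattices have covolume at least one. From \eqref{eq:poisson} and \eqref{eq:weyl},
\begin{equation}\label{eq:split}
|\vartheta(\Theta)|^2\le\sigma^{-n}2^{n/2}\rho(\sqrt2\,\Pi)\rho(\sqrt2A_1)\le\frac{2^{k/2}}{\sigma^n\vv(\Pi)}\,\rho(A_2/\sqrt2)\,\rho(A_1/\sqrt2).
\end{equation}

To apply Lemma \ref{le:RM} we need a crude bound at the scale $\tau$. By Poisson summation, both $\rho(A_1/\tau)$ and $\rho(A_2/\tau)$ are at most $\tau^{n+k}\vv(\Pi)\rho(\tau\Pi')$. A pair $(x,y)$ belongs to $\Pi'$ exactly when $x\in N^0$ and $y\cdot h=R(h,x)$ for all $h\in M$. In that case the component of $\sigma(\Theta x-y)$ in $\R M$ is $B^{\mathrm T}x/\sigma$. For a given $x$, the admissible $y$, if any, form a coset of $\Lambda^*\cap M^\perp$. Hence
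\[
\rho(\tau\Pi')\le\rho(\tau\sigma\Lambda^*)\sum_{x\in N^0}e^{-\pi\tau^2(1+BB^{\mathrm T})[x]/\sigma^2}.
\]
Replace each eigenvalue of $1+BB^{\mathrm T}$ by its minimum with $\tau^2$, and extend the resulting operator by the identity on $\R N$. Its determinant is $(\Delta/\Xi)^2$. Enlarging the sum to $x\in\Lambda$ and applying Poisson summation and \eqref{eq:good}, we get
\[
\rho(\tau\Pi')\le\rho(\tau\sigma\Lambda^*)\,(\sigma/\tau)^n\frac{\Xi}{\Delta}\,\rho(\sigma\tau^{-2}\Lambda^*)\le4(\sigma/\tau)^n\frac{\Xi}{\Delta}.
\]
With \eqref{eq:covol}, this bounds $\rho(A_1/\tau)$ and $\rho(A_2/\tau)$ by $4\sigma^{2(j+k)}abq\,\Xi$. As $\log\sigma\le20\log\tau$, Lemma \ref{le:RM} gives
\[
\rho(A_1/\sqrt2)\,\rho(A_2/\sqrt2)\le C^{1+j+k}(abq\,\Xi)^{t/m},\qquad t=Cm/\log\tau.
\]
By \eqref{eq:hyp}, $t\le Cc/\log A_0\le c/8$. Insert this bound and \eqref{eq:covol} into \eqref{eq:split}, use $n+j-l=2j+k$, and take $m$-th powers.
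\end{proof}

\subsection{Summation over the approximations}
We now estimate the sum over $R$ and the integral over $B$.

\begin{lemma}\label{le:R}
Given $M$, $N$ and $q$, there are $O(q^{n+1/8})$ possible maps $R$ modulo those with values in $\Z$.
\end{lemma}
\begin{proof}
Fix a splitting $N^0=M\oplus\Z^k$. The class of $R$ is determined by a quotient $H$ of $M$ of order $q$, a symmetric pairing $H\times H\to\Q/\Z$, and $k$ characters of $H$. At most $q^l/|\mathrm{Aut}\,H|$ quotients have a given isomorphism type. If $H$ has $p$-rank $e_p$, then it has at most $|\mathrm{End}\,H|\prod_pp^{-e_p(e_p-1)/2}$ symmetric pairings, while $|\mathrm{Aut}\,H|\ge|\mathrm{End}\,H|\prod_p2^{-e_p}$. Each isomorphism type thus contributes at most $q^{l+k}\prod_{p\mid q}2$. Both $\prod_{p\mid q}2$ and the number of abelian groups of order $q$ are $O(q^{1/16})$.
\end{proof}

\begin{lemma}\label{le:B}
For $0\le t\le c/8$ we have
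\[
\int\Delta(B)^{-m}\,\Xi(B)^t\,dB\le C^{(1+j+k)m}\,n^{(2j+k)n/4}\,I.
\]
If $j=k=0$, then the region $\|B\|>\tau$ contributes at most $C^m\tau^{-c}I$.
\end{lemma}
\begin{proof}
Substitute $B_2=E(1+B_1^2)^{1/2}$. The Jacobian is $\Delta(B_1)^k$, and $\Delta(B)=\Delta(B_1)\Delta(E)$. The ordered eigenvalues of $1+B^{\mathrm T}B$ dominate those of $1+B_1^2$, so $\Xi(B)\le\Xi(B_1)\Delta(E)$. Our integral is therefore at most
\[
\int\Delta(E)^{t-m}dE\cdot\int\Delta(B_1)^{k-m}\,\Xi(B_1)^t\,dB_1.
\]
Integrating over the rows of $E$ one at a time, we find that the first factor equals
\begin{equation}\label{eq:rect}
\prod_{\nu=0}^{k-1}\pi^{l/2}\frac{\Gamma\bigl((m-t-\nu-l)/2\bigr)}{\Gamma\bigl((m-t-\nu)/2\bigr)}\le V_l^k\le C^{nk}n^{-lk/2}.
\end{equation}
Here we used $\Gamma(x)/\Gamma(x+l/2)\le1/\Gamma(1+l/2)$ for $x\ge1$.

For the second factor, write the eigenvalues of $B_1$ as $\tan\theta_\nu$ with $|\theta_\nu|<\pi/2$. By Weyl's integration formula it equals
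\[
\omega_l\int\prod_{\nu<\nu'}|\sin(\theta_\nu-\theta_{\nu'})|\prod_{\nu=1}^l(\cos\theta_\nu)^{c+j}\max\bigl(1,(\tau\cos\theta_\nu)^{-1}\bigr)^t\,d\theta,\qquad\omega_l=\prod_{\nu=1}^l\frac{V_\nu}2.
\]
Let $Z_l$ be the last integral with the weight $(\cos\theta_\nu)^c$ for each variable, so that $I=\omega_nZ_n$. The mean of $\log|\sin\theta|$ over a period is $-\log2$. Jensen's inequality in the last variable therefore gives $Z_{\nu+1}\ge2^{-m}Z_\nu$ for $\nu<n$.

The actual weight of a variable is at most $(\cos\theta)^c$ where $\cos\theta\ge1/\tau$, and at most $\tau^{-c}$ elsewhere. Split the integral according to the number $e$ of variables of the second kind, and bound the sines that involve them by $1$. This gives the upper bound
\begin{equation}\label{eq:sym}
\omega_l\sum_{e=0}^l\binom le(\pi\tau^{-c})^eZ_{l-e}\le\frac{\omega_l}{\omega_n}\,2^{(j+k)m}\,I\sum_{e=0}^l\binom le(\pi2^m\tau^{-c})^e.
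\end{equation}
The last sum is at most $2$. Since $2/V_\nu\le n^{\nu/2}$, we have $\omega_l/\omega_n\le n^{(j+k)(n+l+1)/4}$. The first assertion now follows from \eqref{eq:rect} and
\[
(j+k)(n+l)-2lk=j(n+l)+k(n-l)\le(2j+k)n.
\]
If $j=k=0$ and $\|B\|>\tau$, only the terms $e\ge1$ occur in \eqref{eq:sym}. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:variance}]
The bound for $\phi-\phi_0$ follows from the second assertion of Lemma \ref{le:B}.

Let $\Lambda$ be good. The \emph{major arcs} are the sets $\|\sigma^2(\Theta-R)\|\le\tau$, where $R$ is rational and $q(R)\le\tau$. They are pairwise disjoint. Indeed, an integral form $\Theta_0$ of rank $e\ge1$ maps $\Lambda/(\Lambda\cap\ker\Theta_0)$, of covolume at most $C^e$, onto a sublattice of $\Lambda^*$, of covolume at least $C^{-e}$. So $\|\Theta_0\|\gg1$, and distinct centres are at distance $\gg\tau^{-2}$, which exceeds $2\tau\sigma^{-2}$.

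The numbers $\Sg_\tau(G)\phi_0(G)$ are thus the Fourier coefficients of the function that equals $\gamma(R)^m\hat\phi(\Theta-R)$ on the arc about $R$ and vanishes elsewhere. By Parseval's identity, it suffices to show that the squared $L^2$-distance between this function and $\vartheta^m$, modulo even forms, has integral at most $e^{-n}J$ over the good $\Lambda$.

\smallskip
\emph{Major arcs.} The function $e^{\pi\ii R[w]}$ has period $2q(R)\Lambda$. Expand it in characters and apply Poisson summation. With $B=\sigma^2(\Theta-R)$ this gives
\[
\vartheta(\Theta)=\det(1-\ii B)^{-1/2}\sum_{u\in(2q(R))^{-1}\Lambda^*}\gamma_u\,e^{-\pi\sigma^2(1-\ii B)^{-1}[u]},
\]
where $\gamma_0=\gamma(R)$ and $|\gamma_u|\le1$. The real part of $(1-\ii B)^{-1}$ is at least $(1+\tau^2)^{-1}$. So by \eqref{eq:good} the terms $u\ne0$ add up to at most $\rho\bigl(\tfrac{\sigma}{3\tau^2}\Lambda^*\setminus0\bigr)\le e^{-n\sigma}$ in absolute value. Hence
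\[
|\vartheta(\Theta)^m-\gamma(R)^m\hat\phi(\Theta-R)|\le2me^{-n\sigma}|\hat\phi(\Theta-R)|.
\]
By Lemma \ref{le:R} there are $O(2^n\tau^{n+2})$ arcs modulo even forms. Their total contribution is at most $e^{-2n}J$.

\smallskip
\emph{Minor arcs.} Outside the major arcs, the triple in Lemma \ref{le:pointwise} has $j+k\ge1$, or $q>\tau$, or $\|B\|>\tau$. We sum the bound of that lemma over all such triples with $a\le C^j\sigma^l$. The sum is periodic modulo integral forms, so we may integrate modulo these at the cost of a factor $2^n$.

Fix $M$ and $N$. Restriction maps the integral forms on $\Lambda$ onto the lattice of bilinear maps $M\times N^0\to\Z$ that are symmetric on $M$. In orthonormal coordinates this lattice has covolume $a^{-(l+1)}\cdot a^{-k}(b/a)^{-l}=a^{-(k+1)}b^{-l}$. Summing over one class of maps $R$ and integrating over $\Theta$ therefore amounts to integrating over all $B$ with the measure
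\[
a^{k+1}b^l\sigma^{-l(l+1)-2lk}\,dB.
\]
By Lemma \ref{le:R}, and because $c\ge2$ and $t\le c/8$, the sum over the classes satisfies
\[
\sum_Rq^{t-m}\ll\sum_{q\ge1}q^{-1-3c/4}\ll1,
\]
and its part with $q>\tau$ is $O(\tau^{-3c/4})$. Together with Lemma \ref{le:B}, this shows that the triples with $j=k=0$ contribute at most $C^m\tau^{-3c/4}J$.

Now let $j+k\ge1$. Using $a^k\le C^{jk}\sigma^{lk}$ and Lemma \ref{le:B}, we bound the contribution of this pair $(j,k)$ by
\[
C^{(1+j+k)m}\,n^{(2j+k)n/4}\,\sigma^{\alpha}J\int_{\Lambda\ \mathrm{good}}\sum_{M,N}a^{1+t-m}b^{l+t-m}\,d\mu(\Lambda),
\]
where
\begin{align*}
\alpha&=-(2j+k)m-l(l+1)-lk+n(n+1)\\
&=-(2j+k)c-j(n+1-l)\le-(2j+k)c.
\end{align*}
For good $\Lambda$ we have $a,b\ge C^{-(j+k)}$, by \eqref{eq:good} applied to $\Lambda^*\cap M^\perp$ and $N$. By Lemma \ref{le:flags}, the range $x/2<a\le x$, $y/2<b\le y$ contributes at most $C^mx^{t-c-j}y^{t-c-1}$ to the last integral. Both exponents lie in $[-m,-1]$, so summing over powers of two $x,y$ bounds the integral by $C^{(1+j+k)m}$. By \eqref{eq:hyp}, the pair $(j,k)$ thus contributes at most
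\[
C^{(1+j+k)m}\bigl(n^{n/4}\sigma^{-c}\bigr)^{2j+k}J\le(C/A_0)^{(j+k)m}J.
\]
If $A_0$ is large enough, the minor arcs contribute at most $e^{-2n}J$ in total.
\end{proof}

\section{The length of almost all lattices}\label{se:end}

It remains to show that the singular series is seldom small, and to transfer Theorem \ref{th:variance} to $\LL_n(D)$.

\subsection{The singular series}
Choose a basis of $\Lambda$ and view $\Sg_\tau$ as a function on $\Sym_n(\widehat\Z)$, with its Haar probability measure. Squaring the mean that defines $\gamma(R)$ gives $|\gamma(R)|^2\le1/q(R)$. As $\Theta_0$ runs over integral forms modulo even ones, $e^{\pi\ii\Theta_0[w]}$ runs over the characters of $\Lambda/2\Lambda$. So $\sum_{\Theta_0}|\gamma(R+\Theta_0)|^2\le1$ by Bessel's inequality. With Lemma \ref{le:R} we obtain
\[
\sum_{q(R)=q}|\gamma(R)|^{2m}\ll q^{n+1/8}q^{1-m}=q^{1/8-c},
\]
and for $q=1$ only $R=0$ contributes. Hence the complete series $\Sg$ converges in $L^2$, and for $1\le T\le\tau\le\infty$
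\begin{equation}\label{eq:tails}
\|\Sg_\tau-1\|_2^2\ll2^{-c},\qquad\|\Sg_\tau-\Sg_T\|_2^2\ll T^{-7/8}.
\end{equation}
Comparing Fourier coefficients shows that $\Sg$ is the density of $W^{\mathrm T}W$ for a Haar random $m\times n$ matrix $W$ over $\widehat\Z$. It is the product of the corresponding densities $\alpha_p$ over $\Z_p$.

\begin{lemma}\label{le:local}
For fixed $c\ge2$ and $\ve>0$ there is $\delta>0$, independent of $n$, such that $\Sg\ge3\delta$ outside a set of Haar measure at most $\ve$.
\end{lemma}
\begin{proof}
For $T\ge2$, the function $\prod_{p>T}\alpha_p-1$ is a subseries of $\Sg-\Sg_T$. By \eqref{eq:tails} it is therefore enough to prove the assertion for $\alpha_p$, with $p$ fixed.

Let $G\in\Sym_n(\Z_p)$ be Haar random. For each $e\ge1$, the expected number of primitive $x$ modulo $p^e$ with $Gx\equiv0\pmod{p^e}$ is at most $1$. If $v_p(\det G)>e^2$, then the cokernel of $G$ has exponent greater than $p^e$ or rank greater than $e$. There are then at least $p^{e-1}$ such vectors modulo $p^e$ or modulo $p$, respectively. So $v_p(\det G)\le e^2$ with probability at least $1-2p^{1-e}$, and it suffices to bound $\alpha_p$ below on such $G$, for fixed $e$.

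Write $G\simeq G_1\perp G'$, where $G_1$ is unimodular and $G'$ has rank $k\le e^2$. Every integral $\Z_p$-lattice of rank $n$ is represented by $I_{n+3}$ (see \cite{Ko} and \cite[Sec.~1]{KY}). Hence $I_m\simeq G_1\perp K$ for a unimodular $K$ of rank $c+1+k$ that represents $G'$. Only finitely many pairs of classes $(K,G')$ can occur, independently of $n$.

The first $n-k$ columns of $W$ are independent modulo $p$ with probability at least $1/4$. Conditionally on this, $W$ is distributed as $U\left(\begin{smallmatrix}1&Y\\0&W'\end{smallmatrix}\right)$, where $U\in\mathrm{GL}_m(\Z_p)$, $Y$ and $W'$ are independent and Haar random. The matrix $S=U^{\mathrm T}U$ is uniform on the class of $I_m$, so its law dominates Haar measure on that class. The leading blocks of size $n-k$ of $S$ and $W^{\mathrm T}W$ agree. When this block is unimodular and its Schur complement in $S$ is $S'$, its Schur complement in $W^{\mathrm T}W$ is $W'^{\mathrm T}S'W'$.

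Let $h(\cdot)$ denote the Haar measure of a class. The set of symmetric matrices with leading block $\simeq G_1$ and Schur complement $\simeq G'$ has Haar measure $h(G_1)h(G')\le h(G_1)$. By the previous paragraph, it contains $W^{\mathrm T}W$ with probability at least
\[
\tfrac14\,h(G_1)\,h(K)\,\mathrm{Prob}\bigl(W'^{\mathrm T}KW'\simeq G'\bigr).
\]
This set lies in the class of $G$, on which $\alpha_p$ is constant. So $\alpha_p(G)\ge\frac14h(K)\,\mathrm{Prob}(W'^{\mathrm T}KW'\simeq G')$. Nondegenerate classes are open, so this is one of finitely many positive numbers.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{th:main} (1)]
Put $c=m-n-1$. Under the probability density $\phi^2/\|\phi\|_2^2$, the matrix $Z=4\pi\sigma^{-2}G$ is a standard Wishart matrix with $m'=n+1+2c$ degrees of freedom. Thus $\|Z\|\le9m'$ with probability $1-o(1)$. Also, $\det Z$ is a product of independent variables $\chi^2_\nu$ with $m'-n<\nu\le m'$ \cite[Sec.~3.2]{Mu}. It follows that $\log\det Z$ has variance at most $n$ and mean between $n\log(m'/2e)$ and $n\log m'$.

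Choose $\sigma=\sigma_0$ so that the mean of $\log\det G$ is $n\log D$. Then $\sigma_0^2\asymp D/m$, and \eqref{eq:support} holds for $w=n$ with probability $1-o(1)$. Fix $\tau=\sigma_0^{1/15}$. If $C_0$ is large, then \eqref{eq:hyp} holds for every $\sigma=e^{s/2n}\sigma_0$ with $|s|\le n+1$.

Let $\kappa$ be the restriction of $\phi^2/\|\phi\|_2^2$ to the set where \eqref{eq:support} holds and $|\phi-\phi_0|\le\phi/n$. By Theorem \ref{th:variance}, $\int\kappa\,dG\ge1/2$. Since $\tau$ is fixed, changing $\sigma$ only rescales $\phi$ and $\phi_0$. So on its support $\kappa_s$ equals $\phi^2/\|\phi\|_2^2$ for the parameter $\sigma=e^{s/2n}\sigma_0$, and there again $|\phi-\phi_0|\le\phi/n$.

Put $\tilde r(L)=r_m(L)/(\beta(\det L)^{c/2})$, so that $f(G)=\tilde r(L_G)\phi(G)$ for positive definite $G$. We claim that almost every $L$ satisfies
\begin{equation}\label{eq:asym}
|\tilde r(L)-\Sg_\tau(L)|\le(1+|\Sg_\tau(L)|)/n.
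\end{equation}
If $L_G$ violates this and $\kappa_s(G)>0$, then $|f(G)-\Sg_\tau(G)\phi_0(G)|\ge\phi(G)/n$. By Theorem \ref{th:variance}, Lemma \ref{le:transfer} applies with $\ve=n^2e^{-n}$, which proves the claim.

Next, let $F(G)=\sum_{q(R)\le\tau}a_Re^{-\pi\ii\tr RG}$ be any such sum that depends only on the class of $G$. We claim that
\begin{equation}\label{eq:sieve}
\PP\bigl(|F(L)|\ge1\bigr)\ll2^{-n}+\begin{cases}n^2\|F\|_2^2&\text{for all }c,\\ \|F\|_2^2&\text{if }c<\sqrt n.\end{cases}
\end{equation}
Let $\Lambda$ be good, and let $\psi\in L^2(\Sym_n(\R))$ have its Fourier transform supported in the major arc about $0$. As the arcs are disjoint, Parseval's identity gives
\[
\sum_{G\in\SL}|F(G)\psi(G)|^2=\|F\|_2^2\,\|\psi\|_2^2.
\]
Taking $\psi=\phi_0$ and using $\kappa_s\le4|\phi_0|^2/\|\phi\|_2^2$, we get the first case from Lemma \ref{le:transfer}.

If $c<\sqrt n$, then $\tau\ge n^{\sqrt n/60}$ and we can use a narrower weight. Fix a smooth function $g$ supported in $[-1,1]$ such that $\psi_1(x)=\int g(\theta)e^{-\pi\ii\theta x}d\theta$ has $L^2$-norm one. With $z=2n\sigma_0^2/\tau$, put
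\[
\psi(G)=\prod_{\alpha\le\alpha'}z^{-1/2}\psi_1\bigl((G-D\cdot1)_{\alpha\alpha'}/z\bigr).
\]
For $|s|\le1$, the Fourier transform of $\psi(e^{-s/n}G)$ is supported in $\|\sigma_0^2\Theta\|\le\tau$. At least half of the mass of $|\psi|^2$ lies in the ball $\|G-D\cdot1\|\le n^2z$, and on this ball \eqref{eq:support} holds with $w=1/n$. Lemma \ref{le:transfer}, applied to the restriction of $|\psi|^2$ to the ball, gives the second case of \eqref{eq:sieve}.

By passing to subsequences, we may assume that $c\to\infty$ or that $c$ is constant. If $c\to\infty$, then \eqref{eq:tails} and \eqref{eq:sieve} show that $\Sg_\tau(L)\to1$ in probability. By \eqref{eq:asym}, so does $\tilde r(L)$, which is the asymptotic formula.

Let $c$ be constant and $\ve>0$. Take $\delta$ from Lemma \ref{le:local}, and use \eqref{eq:tails} to fix $T$, independent of $n$, with $\|\Sg-\Sg_T\|_2^2\le\ve\delta^2$. The indicator function $F_1$ of the set $|\Sg_T|<2\delta$ has $\|F_1\|_2^2\le2\ve$. It has period $2\,T!$, so its frequencies satisfy $q(R)\le(2\,T!)^n$. For large $n$ this is at most $\tau$, because $\tau\ge n^{n/(60c)}$. We may thus apply \eqref{eq:sieve} to $F_1$ and to $(\Sg_\tau-\Sg_T)/\delta$. It shows that $|\Sg_\tau(L)|\ge\delta$ with probability $1-O(\ve)-o(1)$. For these $L$, \eqref{eq:asym} forces $r_m(L)>0$. Since $\ve$ was arbitrary, the proof is complete.
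\end{proof}

\begin{proof}[Proof of Theorem \ref{th:length}]
Part (1) was proved in Section \ref{se:obs}. Part (2) is Theorem \ref{th:main} (1) with $m=\lceil n\log n\rceil$.

For (3), note that $\lambda=o(n\log n)$. If $m=n+1+c=o(n\log n)$ with $c\ge0$, then $m\le D$, and both $m\log C_0$ and $c\log(n\log n/m)$ are $o(n\log n)$. Hence
\[
\log\bigl(C_0^{\pm m}(D/m)^c\,n^{-n/2}\bigr)=\Bigl(\frac c\lambda-1+o(1)\Bigr)\frac{n\log n}2.
\]
The upper bound for $\ell(L)$ follows from Theorem \ref{th:main} (1) with $c=\max(2,\lceil(1+\ve)\lambda\rceil)$, and the lower bound from Theorem \ref{th:main} (2) with $c=\lfloor(1-\ve)\lambda\rfloor$.
\end{proof}

\end{document}
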